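\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\hh}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\cg}{\mathcal G}
\newcommand{\cf}{\mathcal F}
\newcommand{\cp}{\mathcal P}
\newcommand{\cv}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}

\title{Geometric limits of finitely generated Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Kleinian groups are geometric limits of hyperbolic structures on a given compact 3-manifold $M$. The boundary of $M$ may be compressible, and the limit may be infinitely generated and have cusps of either rank. This extends the characterisation obtained by Ohshika and Soma for Kleinian surface groups to all finitely generated torsion-free Kleinian groups. The first main theorem says that a geometric limit is exhausted by compact pieces which embed in $M$ with their frontiers, and all but boundedly many of their cusps, on nested compressions of $\partial M$. The second says that every hyperbolic manifold with such an exhaustion is a geometric limit, whatever its end invariants are.
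\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A sequence of isomorphic Kleinian groups can converge geometrically to a group of a quite different kind. New rank-two cusps appear in the examples of J{\o}rgensen--Marden \cite{jm} and Kerckhoff--Thurston \cite{kt}. Bonahon--Otal \cite{bo} produced limits with infinitely many cusps, and Brock \cite{br} produced limits in which a whole subsurface has been removed from the original manifold.

Ohshika and Soma \cite{os}, continuing \cite{so}, posed the problem of deciding which groups are geometric limits of sequences in the deformation space of a Kleinian group. They solved it for surface groups with parabolic punctures. Their Theorems A and C identify the limits with certain unions of bricks in $S\times(0,1)$ whose geometrically finite ends are peripheral. Their proof takes a limit of the uniform bi-Lipschitz models of Minsky and Brock--Canary--Minsky, which are specific to surface groups.

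In this paper we solve the problem for every finitely generated torsion-free Kleinian group, and in particular for Schottky groups. Three new phenomena occur. The horizontal surfaces change their topology by compressions, and the limit may forget a free factor. Degenerate ends of the limit may be compressible. Finally, a bounded number of cusps need not be horizontal: they come from roots of boundary curves.

Several earlier results go beyond surface groups. Souto \cite{sou}, extending Otal \cite{ot}, showed that short geodesics in a compression body are unlinked. Our Proposition \ref{links} is a counterpart of this for an arbitrary pared manifold. Biringer--Souto \cite{bs} described manifolds of bounded rank with a lower bound on the injectivity radius, a hypothesis which rules out cusps in the limit. Purcell--Souto \cite{ps} realised certain tame manifolds as limits of knot complements, whose topology varies.

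Our result concerns the question of which hyperbolic manifolds are limits. We do not construct bi-Lipschitz models, and we do not extend the parts of \cite{os} which assert the existence and uniqueness of a manifold with prescribed end invariants.

\section{Main results}

Kleinian groups are torsion-free and manifolds are orientable. A \emph{pared manifold} $(M,P)$ is a compact irreducible 3-manifold $M$ with a union $P\subset\partial M$ of disjoint incompressible annuli and tori, such that every $\pi_1$-injective map of a torus, or of an annulus with boundary in $P$, can be deformed into $P$. It is \emph{elementary} if $\pi_1(M)$ is abelian. We write $\partial_0M$ for the closure of $\partial M\setminus P$.

A \emph{hyperbolic structure} on $(M,P)$ is a hyperbolic manifold whose relative compact core is identified with $(M,P\cup P')$, for some union $P'$ of annuli in $\partial_0M$. It is \emph{minimally parabolic} if $P'=\emptyset$. Fix a connected non-elementary $(M,P)$ with $\partial_0M\ne\emptyset$. We denote by $\cg(M,P)$ the set of geometric limits of Kleinian groups whose quotients are hyperbolic structures on $(M,P)$. If $P$ consists of tori, these quotients are all the hyperbolic manifolds homeomorphic to the interior of $M$.

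We first describe what replaces the horizontal foliation of $S\times(0,1)$. Cut $M$ along finitely many disjoint discs with boundary in $\partial_0M$, discard the balls, and remove an open collar of $\partial_0$ from what remains. We call the result a \emph{level submanifold}, and its components \emph{factors} of $(M,P)$. They are pared by their intersections with $P$. A \emph{filtration} is a sequence
\[
M=M_0\supset M_1\supset\dots\supset M_k
\]
in which each term is a level submanifold of the preceding one. Its \emph{levels} are the surfaces $\partial_0M_j$ with $0<j<k$. An essential simple closed curve or an essential subsurface of a level is \emph{horizontal}.

Consider also disjoint solid tori $V\subset M_k$, each meeting $\partial M_k$ in a single annulus which lies in $\partial_0M_k$ and is incompressible in $V$. Their cores are called \emph{roots}. A \emph{level link} is a link consisting of horizontal curves and roots.

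Next let $N=\hh^3/G$ be non-elementary, and let $N_0$ be the complement of its open $\ve$-cusp neighbourhoods. Suppose that the conformal boundary $\partial_\infty N$ has finite area; it may be empty. Remove from $N\cup\partial_\infty N$ the cusp neighbourhoods and, for each puncture of $\partial_\infty N$, the quotient of a small half-space invariant under the corresponding parabolic element. We denote the resulting manifold by $\bar N_0$. Its boundary consists of a compact \emph{conformal part} and a \emph{parabolic part}. Its ends are the ends of $N_0$ which are not geometrically finite.

A \emph{truncation} of $N$ is a compact connected submanifold $K\subset\bar N_0$ containing the conformal part, whose frontier is as follows. Each component is a properly embedded surface of negative Euler characteristic, whose boundary curves are essential in the parabolic part. Each component either is incompressible in $N$ or cuts off a product neighbourhood of an end. Thus $\partial K$ is the union of the frontier, a conformal part $\partial_\infty K$ and a parabolic part $\partial_pK$.

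\begin{definition}\label{adm}
Let $L$ be a link in $(M,P)$, let $E$ be the complement of an open regular neighbourhood of $L\cup P$, and let $\partial_pE$ be the frontier of $E$. An embedding $K\subset E$ of a truncation is \emph{admissible} if the following hold.
\begin{enumerate}[\rm(i)]
\item There is a filtration for which $L$ is a level link and every component of the frontier of $K$ is horizontal.
\item $K\cap\partial_0M=\partial_\infty K$, and $K\cap\partial_pE$ is $\partial_pK$ with a collar of the curves $\partial_pK\cap\partial_\infty K$ removed. These collars are therefore annuli running from $\partial_pE$ to $\partial_0M$.
\item Each component $O$ of the closure of $E\setminus K$ is a pared manifold, possibly elementary, with respect to $O\cap(\partial_pE\cup\partial_pK)$.
\end{enumerate}
We say that $N$ is \emph{layered over} $(M,P)$ if $\partial_\infty N$ has finite area and every compact subset of $\bar N_0$ lies in a truncation which has an admissible embedding in some factor of $(M,P)$.
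\end{definition}

\begin{mtheorem}\label{A}
If $G\in\cg(M,P)$ is non-elementary, then $\hh^3/G$ is layered over $(M,P)$.
\end{mtheorem}

\begin{mtheorem}\label{B}
If $G$ is a non-elementary Kleinian group and $\hh^3/G$ is layered over $(M,P)$, then $G\in\cg(M,P)$.
\end{mtheorem}

For $(S\times I,\partial S\times I)$, the components of levels are the surfaces $S\times\{t\}$ and roots can be made horizontal. This is the situation of \cite{os}, and (ii) is the condition that geometrically finite ends be peripheral. An example of a root which is not horizontal is a one-sided simple closed curve in the middle surface of a twisted $I$-bundle.

Only finitely many compact orientable irreducible 3-manifolds with non-empty boundary have a given fundamental group \cite{sw}. The two theorems therefore determine the non-elementary geometric limits of all Kleinian groups isomorphic to a given finitely generated one of infinite covolume. They also have the following consequences.

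\begin{mcorollary}\label{C}
Let $N=\hh^3/G$ be non-elementary, with $\partial_\infty N$ of finite area. Whether $G$ belongs to $\cg(M,P)$ depends only on the homeomorphism type of $\bar N_0$ together with its conformal part. If $G$ is finitely generated, it belongs to $\cg(M,P)$ exactly when the truncation obtained by cutting off the degenerate ends has an admissible embedding in a factor of $(M,P)$.
\end{mcorollary}

\begin{mcorollary}\label{D}
A non-elementary Kleinian group is a geometric limit of Schottky groups of unrestricted rank if and only if each of its finite subsets lies in a subgroup whose quotient is layered over some handlebody. The same holds for quasi-Fuchsian groups of unrestricted type, if products of closed surfaces with $I$ are allowed as well as handlebodies.
\end{mcorollary}

For example, a closed surface group without parabolics is a limit of Schottky groups if and only if it has a degenerate end.

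We now outline the proofs. The main tool for Theorem \ref{A} is Lemma \ref{contact}. It says that a boundary which is incompressible in the complement of an obstacle can be moved inwards, with bounded area, until it almost touches the obstacle. We use it three times. First the obstacles are the short geodesics which become cusps, and we find that they form a level link. In the limit, the levels cut $N_0$ into regions with compact frontier. Next the obstacles are geodesics far out in a region, and we find that all its ends are tame. Lastly the obstacles are cross-sections of these ends, and we find that they are horizontal.

For Theorem \ref{B} we pass to the covers associated with the truncations and pinch pants decompositions of their frontiers. An estimate independent of the number of curves shows that this does not alter the limit. We then glue the pinched manifold into a hyperbolic structure on the complement of a level link, and recover $M$ by Dehn filling.

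\section{Preliminaries}

\subsection{Three-manifolds}
We use the following standard results.

\begin{enumerate}[\rm(T1)]
\item Let $X$ be compact and irreducible and $T\subset\partial X$ incompressible. Every essential map of a torus, or of a product $(F\times I,F\times\partial I)$ into $(X,T)$, is homotopic into the characteristic submanifold of $(X,T)$, which consists of $I$-bundles and Seifert pieces \cite{js,jo}. Disjoint homotopic incompressible surfaces are parallel \cite{wa}.
\item Suppose that the metric of such an $X$ is a product near the boundary. Disjoint, non-parallel, two-sided essential surfaces can be isotoped to surfaces of least area in their homotopy classes, or to boundaries of thin neighbourhoods of one-sided surfaces which the least area maps cover \cite{fhs}. Enlarging the metric away from a given map gives the following, as in \cite{bon2}. A $\pi_1$-injective proper map $f$ which is homotopic to a two-sided embedding is homotopic to an embedding in any given neighbourhood of its image, of area at most $\mathrm{area}(f)+1$.
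\item A pared manifold has finitely many factors up to homeomorphism. This follows from the uniqueness of the characteristic compression body \cite{bon1}.
\end{enumerate}

The next lemma is the familiar twisting construction of \cite{kt,bo}.

\begin{lemma}\label{twist}
Cut $M$ along the levels of a filtration and reglue by Dehn twists. At each root, perform the Dehn surgery given by twisting along the annulus which joins the root to $\partial M_k$ inside its solid torus. The result is homeomorphic to $(M,P)$.
\end{lemma}

\begin{proof}
The twists along the annuli give a homeomorphism from the surgered $M_k$ to $M_k$ which preserves every component of $\partial_0M_k$. Now $M_{j-1}$ is obtained from $M_j$ by adding a collar, balls and 1-handles. Its homeomorphism type depends only on which boundary components carry the feet of the handles. The lemma follows by downward induction on $j$.
\end{proof}

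\subsection{Hyperbolic manifolds}
Thick and thin parts are taken with respect to a fixed small $\ve$. The \emph{electric distance} is the infimum of the lengths of paths, counting only their parts outside the Margulis tubes. Electric neighbourhoods of compact sets are relatively compact, and coverings do not increase electric distance. We write $C(Y)$ for the convex core of $Y$. If it is two-dimensional, $\partial C(Y)$ means its double.

Besides the tameness theorem \cite{ag,cg} we use the following.

\begin{enumerate}[\rm(H1)]
\item Let $X$ be geometrically finite of infinite volume. Let $W$ be a component of $\bar X_0$ cut along incompressible surfaces, discs being allowed, and let $(W,Q)$ be pared with $Q$ in the parabolic boundary. The cover associated with $\pi_1(W)$ is a geometrically finite structure on $(W,Q)$, and the complement of the lift of $W$ is a collar. See \cite{mo}.
\item (Covering theorem \cite{ca1}.) Let $N$ have infinite volume and let $H<\pi_1(N)$ be finitely generated. The image of $C(\hh^3/H)$ meets $N_0$ inside the union of a compact set and finitely many product neighbourhoods of degenerate ends.
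\item (Thurston, Ahlfors--Bers; see \cite{mo}.) A pared manifold has a geometrically finite, minimally parabolic structure with any prescribed conformal boundary. A multicurve $\cp\subset\partial_0M$ is called \emph{pinchable} if $M$ remains pared when a neighbourhood of $\cp$ is added to $P$. In the non-elementary case there is a pinchable pants decomposition of $\partial_0M$, that is, maximal cusps exist; see \cite{ch}.
\item (Strong density \cite{ns,oh2}, and opening of cusps \cite{oh1}.) A minimally parabolic structure $Y$ on $(M,P)$ is a strong limit of geometrically finite, minimally parabolic ones. So is every geometrically finite structure $Y$ on $(M,P)$, and in that case the conformal structures on the components of $\partial_0M$ missing $P'$ can be kept fixed. The identifications with $M$ can be chosen to tend to isometries on compact subsets of $Y$, and to conformal maps on compact subsets of $\partial_\infty Y$.
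\item (Drilling and filling \cite{bb}; see \cite{fps} when there are rank-one cusps.) Let $Y$ be geometrically finite and $L\subset Y$ a geodesic link of total length $\ell$. Given $J>1$ and $\delta>0$, if $\ell$ is small enough then $Y\setminus L$ has a geometrically finite structure with the same conformal boundary, which is $J$-bi-Lipschitz to $Y$ on the $\delta$-thick part. The other short geodesics remain geodesics up to isotopy, and their lengths at most double. Conversely, sufficiently long Dehn fillings of a geometrically finite manifold are hyperbolic, with the other cusps preserved, and converge to it geometrically.
\item (Bowditch \cite{bow}.) The radius of a ball embedded in the convex core of a hyperbolic structure on $M$ is bounded in terms of $M$.
\item (Sullivan \cite{su}.) A finitely generated Kleinian group has no invariant line field on its limit set.
\item (Canary \cite{ca2}.) A curve of length $\delta$ on $\partial_\infty Y$ is homotopic, outside the convex core, to a loop on $\partial C(Y)$ of length at most $45\delta e^{\delta/2}$.
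\end{enumerate}

\section{Moving the boundary towards an obstacle}

In \S\S\ref{ss:straight} and \ref{ss:contact}, $(W,Q)$ is a connected non-elementary pared manifold with $\Sigma=\partial_0W\neq\emptyset$. Constants depend only on $(W,Q)$ and $\ve$.

\subsection{Straight maps}\label{ss:straight}
Fix a triangulation of $W$, with face identifications allowed, in which the components of $Q$ are ideal vertices. We require it to induce a one-vertex triangulation on each closed component of $\Sigma$ and an ideal triangulation on the others. A \emph{straight map} from $W$ to a hyperbolic structure $Y$ is a map in the given homotopy class which sends ideal vertices to cusps and simplices to possibly degenerate geodesic simplices.

The treatment of tubes in the next lemma adapts an argument of Agol--Liu \cite{al}, which they developed from work of White.

\begin{lemma}\label{straight}
There is $D_1$ with the following property. Let $Y$ be a geometrically finite, minimally parabolic structure on $(W,Q)$, and let $U$ be the $D_1$-neighbourhood of a thick point or of a closed geodesic. If $f$ is a straight map and $f(\Sigma)$ misses $U$, then $f$ has degree zero over $U$.
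\end{lemma}

\begin{proof}
The image of $f$ has bounded volume. The thick part is connected and non-compact, so the volume of a ball about a thick point grows at least linearly with the radius. It therefore suffices to find $R$ such that $f$ has degree zero over the tube $T$ of radius $R$ about a closed geodesic $\gamma$, whenever the tube of radius $R+10$ is embedded and misses $f(\Sigma)$.

Lift $f$ to the covers associated with $\langle\gamma\rangle$. Consider the cellular chain complex of the cover of $W$, modulo the simplices whose images miss $T$. It is finite-dimensional. In cylindrical coordinates on $T$, the Thom class is represented by
\[
\omega=\frac{\sinh r\,dr\wedge d\theta}{2\pi(\cosh R-1)} .
\]
Suppose that the degree is not zero. The cap product of the fundamental cycle with a generator of $H^1(\hh^3/\langle\gamma\rangle)$ is then a relative 2-cycle on which $\omega$ does not vanish. Cycles of minimal support span all cycles, so $\int_z\omega\ne0$ for a primitive integral cycle $z$ of minimal support.

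Let $t$ be the number of triangles of $W$. If all three sides of a geodesic triangle meet a convex set, then its incentre is within distance $10$ of that set. Hence each triangle of $W$ has at most one lift with three sides meeting $T$. The columns of the boundary matrix therefore have $\ell^1$-norm at most $2$, apart from at most $t$ columns of norm at most $3$.

Restrict the matrix to the $n$ columns supporting $z$. It has rank $n-1$, and every non-zero row has at least two non-zero entries. The norms of the non-zero rows thus exceed $2$ by at most $2n+t-2(n-1)=t+2$ in total. A row of norm $2$ says that two coefficients of $z$ agree up to sign. After these identifications there remain at most $t+2$ equations, each of norm at most $t+4$. By Cramer's rule the coefficients of $z$ are at most $(t+4)^{t+2}$ in absolute value.

The parts in $T$ of the lifted triangles have total area at most $\pi t$. Since $\int_z\omega$ is an integer,
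\[
1\le\Bigl|\int_z\omega\Bigr|\le\frac{t\,(t+4)^{t+2}}{2(\cosh R-1)} .
\]
This fails for large $R$.
\end{proof}

\subsection{First contact}\label{ss:contact}
Let $Y$ be a geometrically finite structure on $(W,Q)$, identified with the interior of $W$. An \emph{obstacle} is a compact polyhedron $Z\subset Y_0\cap C(Y)$ which contains a closed geodesic or a thick point, has no component lying in a ball, and is such that $\Sigma$ is incompressible in $W\setminus Z$.

Let $g\colon\operatorname{Int}\Sigma\to Y\setminus Z$ be homotopic in $W\setminus Z$ to the inclusion. A \emph{patch} is the restriction of $g$ to a connected essential subsurface $F$ with $\chi(F)<0$ such that $g(\partial F)$ lies in the cuspidal part of $Y$.

The interpolation below is in the manner of Canary \cite{ca1}. The weights are borrowed from Hass--Scott \cite{hs}.

\begin{lemma}\label{contact}
There is $D$ such that the following hold for every $Y$ and every obstacle $Z$.
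\begin{enumerate}[\rm(1)]
\item Given a compact set $B\subset Y$, there is a map $g$ as above which comes within distance $D$ of $Z$, and is $3$-Lipschitz on $g^{-1}(B)$ for some finite-area hyperbolic metric on $\operatorname{Int}\Sigma$.
\item There is a patch of area at most $D$ in the electric $D$-neighbourhood of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c$ be a sufficiently large universal constant. Suppose that $\partial C(Y)$ comes within distance $D_1+c+1$ of $Z$. We then obtain $g$ by pushing $\partial C(Y)$ slightly outwards and closing up the cusps not belonging to $Q$ by annuli outside $B$. Otherwise (H4) allows us to assume that $Y$ is minimally parabolic, provided that we find a $2$-Lipschitz map in that case.

We shall construct $2$-Lipschitz maps $g_0,g_1,\dots,g_l$ from hyperbolic surfaces, where $g_0$ is $\partial C(Y)$ and $g_l$ is the boundary of a straight map. The homotopy from $g_j$ to $g_{j+1}$ will stay within distance $c$ of $g_j$. We stop at the first $g_j$ which comes within distance $D_1+c$ of $Z$, and this is the required map. There must be one. Otherwise the straight map would have degree one over the $D_1$-neighbourhood of $Z$, contrary to Lemma \ref{straight}. We move one component of $\Sigma$ at a time.

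For the first step let $\lambda$ be the bending lamination of the component. Choose simple closed geodesics $a_k$ converging projectively to $\lambda$, or arbitrarily if $\lambda$ is empty. Spin a triangulation many times around $a_k$. In the closed case we take $a_k$ as an edge and spin the vertex around it. The geodesic edges then cross $\lambda$ at angles which tend to zero. A limit of segments of these edges does not cross $\lambda$, so it is geodesic in $Y$. Hence, for large $k$, the edges lift to uniform quasi-geodesics of $\hh^3$. Every point of a geodesic triangle is within distance $1$ of its sides. So straightening the triangulation, with the vertex moved onto the closed geodesic homotopic to $a_k$, is a homotopy within distance $c$ of $\partial C(Y)$.

This triangulation is joined to the fixed one by flips \cite{ha}. A flip is realised by a homotopy across a geodesic tetrahedron, which lies within distance $c$ of the union of any two of its faces. No edge degenerates, because the surfaces are $\pi_1$-injective in $Y\setminus Z$. A straightened ideal triangulation induces a complete hyperbolic metric, so the punctured case is finished.

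In the closed case we must also move the vertex. The edges $e$ act as isometries of $\hh^3$. We keep the lifted vertex at a minimum of
\[
x\longmapsto\sum_e w_e\cosh d(x,ex),
\]
for weights $w_e\geq0$ not all zero. When the edges of positive weight generate a non-elementary group, the minimum is unique and depends continuously on the weights. We can therefore move until the edge to be flipped is the only one of weight zero, and then flip it. When the weights concentrate on $a_k$ the minimum approaches the axis of $a_k$, and we reach the initial position by sliding along that axis.

At a minimum, the directions of the edges do not lie in an open hemisphere, so the cone angle is at least $2\pi$. Replace the triangles by comparison triangles of curvature $-1/4$, with slightly longer sides if some of them degenerate. The cone angle is still at least $2\pi$. By the Ahlfors--Schwarz lemma the map is $2$-Lipschitz for the hyperbolic metric in the conformal class. Dividing the motions of the vertex into short steps completes the construction.

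(2) Take $B$ to be a large electric neighbourhood of $Z$, and let $g(x)$ be within the distance given by (1) of $Z$. There is a uniform $\ve'<\ve/3$ such that no loop of length at most $3\ve'$ through $g(x)$ is parabolic. Delete from $\Sigma$ those $\ve'$-thin collars and cusps whose cores are parabolic in $Y$. Let $F$ be the component containing $x$.

Then $F$ consists of boundedly many thick pieces of bounded diameter, joined by thin collars. A collar whose core is loxodromic in $Y$ maps into a Margulis tube. A collar whose core is trivial in $Y$ maps into the $\ve$-neighbourhood of $Z$, since its short loops are non-trivial in $Y\setminus Z$. This proves (2), after enlarging $D$.
\end{proof}

\begin{lemma}\label{patches}
Let the obstacle $Z$ be a union of closed geodesics in the interior of $Y_0$. Up to homotopy in $Y\setminus Z$ keeping the boundary in the cuspidal part, the number of patches is bounded.
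\end{lemma}

\begin{proof}
Each boundary curve of a patch is homotopic in $W\setminus Z$ into one of the boundedly many parabolic annuli and tori of $\partial W$. If it is not homotopic into it within $\partial W$, apply (T1). The curve is then either the core of an annulus in which a Seifert piece meets $\Sigma$, or the image of the core of a parabolic annulus under the involution of an $I$-bundle. There are boundedly many such curves, and so boundedly many subsurfaces $F$.

Two inequivalent patches with the same $F$ would give an essential annulus in $Y_0\setminus Z$ with boundary in $\partial Y_0$, and hence an embedded one. This annulus is parallel to $\partial Y_0$ in $Y_0$. The region of parallelism has parabolic fundamental group, so it contains no closed geodesic. The annulus is therefore inessential in $Y_0\setminus Z$, a contradiction.
\end{proof}

\subsection{Short links}

\begin{prop}\label{links}
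There is $\ell>0$, depending only on $(M,P)$, as follows. Let $L$ be a geodesic link of total length less than $\ell$ in a geometrically finite, minimally parabolic structure on $(M,P)$. Then $L$ is a level link. Moreover, the filtration and the exterior $E_0$ of $L\cup P$ can be chosen with these properties.
\begin{enumerate}[\rm(1)]
\item The levels meet $E_0$ in incompressible surfaces of negative Euler characteristic.
\item Each piece $W$ into which they cut $E_0$, called a \emph{slab}, has a pared structure $(W,Q)$ with $Q\subset\partial_pE_0$, taken from a finite list depending only on $(M,P)$.
\item Given filtrations of the slabs, the filtration of $M$ can be refined so that their levels become horizontal.
\end{enumerate}
\end{prop}

\begin{proof}
We treat the components of $L$ one at a time. At each stage we have a term $M_j$, a union $\cv\subset M_j$ of solid tori around the roots found so far, and a sublink $L'$ still to be treated. The sublink lies in $M_j^\circ=\overline{M_j\setminus\cv}$, which we pare by $P$ and the frontier of $\cv$. A level submanifold of $M_j^\circ$ extends across $\cv$ to one of $M_j$.

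The solid tori will meet the boundary in non-longitudinal annuli, except in factors which are themselves solid tori. It follows that the components of $M_j^\circ$ have finitely many possible types. Indeed, cut them along discs until $\partial_0$ is incompressible, and glue $\cv$ back. By an outermost arc argument we get boundedly many solid tori and factors with incompressible $\partial_0$. In the latter the frontier of $\cv$ consists of essential annuli. By (T1) and (T3) there are finitely many such configurations.

Cutting along discs disjoint from $L'$, pass to a next term for which $\partial_0M_j^\circ$ is incompressible in $M_j^\circ\setminus L'$. If $L'$ is empty, add one parallel term and stop. Otherwise let $W$ be a component of $M_j^\circ$ meeting $L'$. Drill out the roots using (H5), and let $Y$ be the cover associated with $W$. By (H1), $L'\cap W$ is a short geodesic link in a structure on $W$. If $W$ is elementary, it is a solid torus whose core is $L'\cap W$, and we declare this core to be a root.

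If $W$ is non-elementary, apply Lemma \ref{contact}(1) with $Z=L'\cap W$. A component of the surface $g$ comes within distance $D$ of a component $\gamma$ of $Z$. The Margulis tube $T$ of $\gamma$ has a radius $R$ which is large when $\ell$ is small. The component is not contained in $T$, since $\pi_1(T\setminus\gamma)$ is abelian. So it has a point at distance $R/2$ from $\gamma$. An essential loop of bounded length through this point maps into $T\setminus\gamma$, and its image is too short to be a multiple of the meridian. By (T1), there is an embedded annulus in the exterior of $Z$ joining $\partial_0W$ to a non-meridional curve on the boundary of a neighbourhood of $\gamma$.

If this curve is a longitude, push $\partial_0W$ along the annulus. This gives a next level which contains $\gamma$ and encloses the rest of $L'$. If it is not a longitude, add to $\cv$ a regular neighbourhood of the union of $\gamma$ and the annulus. In both cases remove $\gamma$ from $L'$ and repeat. Thus $L$ is a level link.

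For $E_0$ we use the solid tori just found as the neighbourhoods of the roots. Every level is incompressible to the outside. The levels obtained by cutting along discs meet $E_0$ in surfaces which are incompressible to the inside by construction. The other levels meet $E_0$ in surfaces parallel to essential subsurfaces of these. Components which are annuli or tori are parallel to $\partial_pE_0$, and we remove their regions of parallelism from $E_0$. This gives (1).

A slab is either a component of the last $M_j^\circ$ or a relative compression body between two levels, whose boundary has bounded complexity. In the second case $Q$ consists of the vertical boundary and of the annuli and tori just absorbed. This gives (2).

A filtration of an innermost slab simply continues that of $M$. Let $W\supset W_1\supset\dots\supset W_l$ filter the slabs between $M_j$ and $M_{j+1}$, and let $C_i$ be the collar between $M_{j+1}$ and $W_i$. We insert the terms $M_{j+1}\cup C_i\cup W_i$ with $i$ increasing, followed by the terms $M_{j+1}\cup C_i$ with $i$ decreasing. This gives (3).
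\end{proof}

\section{Pinching and rigidity}

\subsection{Pinching many curves}
We need a form of McMullen's estimate \cite{mc1}, which was extended beyond Bers slices in \cite{cchs,ch}. It is essential for us that the constant does not depend on the manifold, so we include a proof. It follows McMullen's method, and settles for a weaker exponent.

\begin{lemma}\label{estimate}
Let $\hh^3/H$ be a geometrically finite, minimally parabolic structure on some pared manifold. Suppose that a pinchable multicurve is the core of disjoint annuli of modulus at least $m$ in the conformal boundary. Let $\mu$ be a Beltrami differential with $|\mu|\le1$, supported in their middle thirds. If $\eta\in H$ is primitive with translation length in $[1/C,C]$, then the derivative of its complex length in the direction $\mu$ is $O(m^{-1/2})$, with a constant depending only on $C$.
\end{lemma}

\begin{proof}
Put $\kappa=m^{-1/2}$, which we may assume small, and let $\eta$ fix $0$ and $\infty$. The injectivity radius along its axis is bounded below in terms of $C$. The derivative is a constant multiple of $\int_{\CC^*/\langle\eta\rangle}\mu z^{-2}\,dA$. Using a partition of unity we write it as $\int_\CC\mu\psi\,dA$, where $\psi$ has uniformly bounded support and Lipschitz constant.

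Consider a lifted annulus whose middle third meets the support of $\psi$. It is simply connected, and its stabiliser is generated by a loxodromic element $\gamma$ with fixed points $p,q\in\CC$. By pinchability, different lifts have different axes. For $z$ in the middle third, Koebe's theorem gives $|\gamma z-z|=O(\kappa^2)\,d(z,\Lambda_H)$. Write
\[
\frac1{\gamma z-p}=\frac\lambda{z-p}+b .
\]
Since $\lambda$ is a cross-ratio of $z,\gamma z,p,q$, we obtain
\begin{equation}\label{small}
\lambda=1+O(\kappa^2),\qquad |b|\,|z-p|=O(\kappa^2),\qquad |b|\,|q-p|=O(\kappa^2).
\end{equation}
Also $|b|$ is bounded below. Otherwise the 2-jet of $\gamma$ at a point of the support of $\psi$, and hence $\gamma$ itself, would be close to the identity.

In the coordinate $w=\kappa/(b(z-p))$ the map $\gamma$ is $w\mapsto\lambda w+\kappa$. Let $E_\gamma=\{|\operatorname{Im}w|>1\}$. In the $z$-plane this is a pair of discs of diameter $\kappa/|b|$, tangent at $p$. Let $u(w)$ equal $w^{-3}$ on $E_\gamma$ and $0$ elsewhere, and put $x=\operatorname{Re}w$. The measure $(1+|w|)|\nabla u|$ is finite, and $\partial_xu$ has bounded variation. Hence
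\[
\bigl\|\lambda^2u(\lambda w+\kappa)-u(w)-\kappa\,\partial_xu\bigr\|_{L^1}=O(\kappa^2).
\]
By invariance, $\mu$ pairs to zero with $\gamma^*(u\,dw^2)-u\,dw^2$. On $E_\gamma$ we have $\partial_xu=-3w^{-4}$ and $dz^2=(\kappa/b)^2w^{-4}dw^2$. It follows that $\int_{E_\gamma}\mu\,dA=O(\kappa)\,\mathrm{area}(E_\gamma)$. As $\diam E_\gamma=O(\kappa)$, the same bound holds for $\int_{E_\gamma}\mu\psi\,dA$.

Let $\gamma'$ be another such element. We have
\[
\tr[\gamma,\gamma']-2=\frac{b^2b'^2}{\lambda\lambda'}(p-p')(p-q')(q-p')(q-q'),
\]
and this is at least $1/2$ in modulus by J{\o}rgensen's inequality. If $E_{\gamma'}$ meets $E_\gamma$ and is not larger, it follows that $\diam E_{\gamma'}=O(\kappa^2)\diam E_\gamma$.

Select a disjoint family of the $E_\gamma$ greedily, in order of decreasing diameter. By \eqref{small} and the last estimate, the support of $\mu\psi$ is covered by the neighbourhoods of radius $O(\kappa)\diam E_\gamma$ of the selected sets. Each neighbourhood exceeds $E_\gamma$ by an area $O(\kappa)\,\mathrm{area}(E_\gamma)$. The selected sets have bounded total area, so $\int\mu\psi\,dA=O(\kappa)$.
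\end{proof}

Let $G$ be a non-elementary Kleinian group. A \emph{strong approximation} of $G$ is a sequence of subgroups $G_i$, each element of $G$ lying in all but finitely many of them, together with discrete faithful representations $\rho_i$ of $G_i$. We require that $\rho_i(g)\to g$ for all $g$ and that $\rho_i(G_i)\to G$ geometrically.

\begin{prop}\label{pinch}
Let $(G_i,\rho_i)$ be a strong approximation of $G$ by geometrically finite, minimally parabolic structures on pared manifolds. Let $\cp_i$ be a pinchable pants decomposition of some components of the conformal boundary, with all lengths at most $\delta_i\to0$. Let $\rho_i'$ be the structure given by {\rm(H3)} in which $\cp_i$ is parabolic and the other components keep their conformal structures. After conjugation, $(G_i,\rho_i')$ is a strong approximation of $G$.
\end{prop}

\begin{proof}
Fix $i$ for the moment. Let $\sigma$ and $\sigma'$ be two conformal boundaries on which the curves of $\cp_i$ have length at most $\delta_i$, and which agree on the other components. The curves have collars of modulus at least $m\asymp1/\delta_i$. Insert a flat cylinder of modulus $s$ along each curve, obtaining $\sigma_s$ and $\sigma'_s$.

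The tangent to either path is represented by a Beltrami differential of norm $O(1/(m+s))$ on the middle thirds of the enlarged collars. Take a primitive element with translation length in a fixed compact subset of $(0,\infty)$. By Lemma \ref{estimate}, for large $i$ its complex length varies along either path, in either direction, by at most
\[
O\Bigl(\int_0^\infty(m+s)^{-3/2}ds\Bigr)=O(\delta_i^{1/2}).
\]

The Teichm\"uller distance from $\sigma_s$ to $\sigma'_s$ tends to zero as $s\to\infty$. Indeed, corresponding pairs of pants become conformally equivalent when half-infinite cylinders are attached. The equivalence is asymptotic to a translation in each cylinder, and these translations are absorbed in the long cylinders. So complex lengths for $\sigma$ and $\sigma'$ differ by $O(\delta_i^{1/2})$.

Take $\sigma$ to be the conformal boundary of $\rho_i$, and let $\sigma'$ run through approximations of $\rho_i'$ given by (H4). We obtain the following.

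\smallskip
$(*)$ \emph{If $\eta_i\in G_i$ are primitive, and one of $\tr^2\rho_i(\eta_i)$ and $\tr^2\rho'_i(\eta_i)$ has a limit in $\CC\setminus[0,4]$, then the other has the same limit.}
\smallskip

The same holds for bounded powers of primitive elements. Fix a two-generator Schottky subgroup $A<G$. By $(*)$ we can conjugate $\rho_i'$ so that it converges to the identity on $A$. By J{\o}rgensen's inequality, neither sequence of groups then has non-trivial elements tending to the identity. So a sequence of their elements with a loxodromic limit consists of bounded powers of primitive elements.

Now suppose that one of $\rho_i(g_i)$ and $\rho'_i(g_i)$ converges to $h$. The elements $a\in A$ for which $ha$ is loxodromic are Zariski dense, since $\tr(ha_0a_1^k)\to\infty$ for a fixed $a_1\neq1$ and generic $a_0$. Apply $(*)$ to $g_ia$ for these $a$. Four linearly independent choices of $a$ show that the other sequence is bounded. Any limit $h'$ of it satisfies $\tr^2(h'a)=\tr^2(ha)$ on a Zariski dense set, so $h'=h$. This proves both algebraic and geometric convergence.
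\end{proof}

\subsection{Line fields}
The next lemma is a variant of the blow-up argument in \cite[Theorem 2.9]{mc2}. It does not presuppose a bound on the injectivity radius.

\begin{lemma}\label{rigid}
Let $G$ be an increasing union of non-elementary finitely generated groups $G_i$. Suppose that each component of $\Omega_{G_i}$ either is a component of $\Omega_G$, or is simply connected with quotient of area at most a constant independent of $i$. Then $G$ has no invariant line field on $\Lambda_G$.
\end{lemma}

\begin{proof}
Suppose that there is one. By (H7) its support has a point $\xi$ of approximate continuity which lies in every $\Omega_{G_i}$. In particular, no non-trivial element fixes $\xi$. Take a ray to $\xi$ from an interior point of the convex hull of $\Lambda_G$. It leaves the convex hull of $\Lambda_{G_i}$ at a point $p_i$, and $p_i\to\xi$.

The component of $\Omega_{G_i}$ containing $\xi$ is of the second kind. So $p_i$ projects to an incompressible pleated surface of bounded area, and some $g_i\ne1$ moves $p_i$ by at most a constant $l$. Let $q_i$ be the first point of the ray which $g_i$ moves by at most $l+1$. Since $\xi$ is not a fixed point, each element occurs only finitely often among the $g_i$. By discreteness, $q_i\to\xi$.

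Put $\xi=0$, make the ray vertical, and rescale so that $q_i$ is at height $1$. The line fields converge in measure to a constant one. A subsequence of the rescaled $g_i$ converges to an element $g$ preserving it, so $g$ fixes $\infty$. The displacement of $g$ at a point of the vertical axis therefore tends to its translation length, which is at most $l$, as the height tends to $\infty$. But by the choice of $q_i$ this displacement is at least $l+1$ at all heights above $1$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Cutting a limit into regions}\label{ss:regions}
In \S\S\ref{ss:regions}--\ref{ss:A}, $G\in\cg(M,P)$ is non-elementary and $N=\hh^3/G$. By (H4), $G$ is the limit of groups $G_n$ whose quotients $N_n$ are geometrically finite and minimally parabolic.

\begin{lemma}\label{conf}
The surface $\partial_\infty N$ has finite area. After replacing $(M,P)$ by a factor, we may assume that $\Lambda_{G_n}\to\Lambda_G$.
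\end{lemma}

\begin{proof}
Pass to a subsequence so that $\Lambda_{G_n}$ converges, and let $\Omega\subset\Omega_G$ be the complement of the limit. A divergent sequence $g_n\in G_n$ has its attracting and repelling points in that limit. Hence, as in \cite{jm}, each compact subset of $(\hh^3\cup\Omega)/G$ embeds in $N_n\cup\partial_\infty N_n$ for large $n$. The Poincar\'e metrics converge, so $\Omega/G$ has finite area.

The set $\Omega$ is dense in $\Omega_G$. Otherwise a half-space embedded in $N$ would lie in the limit of the convex cores, contrary to (H6). A holomorphic embedding of a surface of finite type into a connected Riemann surface omits only finitely many points. Thus $\partial_\infty N$ has finite area, and $(\Omega_G\setminus\Omega)/G$ is finite.

Take small hemispheres about these finitely many points. For large $n$ they give disjoint properly embedded discs in $N_n\cup\partial_\infty N_n$. Cut along them, and replace $G_n$ by the group of the component containing the base point. Every loop of $N$ can be chosen to miss the hemispheres, so the new groups still converge to $G$. Their limit sets avoid the discs under the hemispheres, and so converge to $\Lambda_G$. By (T3) we may assume that the factor is fixed.
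\end{proof}

\begin{lemma}\label{geod}
There is $r$ such that every end of $\bar N_0$ is the limit of a sequence of closed geodesics of length at most $r$.
\end{lemma}

\begin{proof}
Let $x_i$ be any sequence of thick points leaving every compact subset of $\bar N_0$. Since $\partial_\infty N$ has finite area, they lie deeper and deeper in $C(N)$. The bound (H6) passes to $N$. So any limit of $(N,x_i)$ has bounded injectivity radius everywhere. It is thus non-elementary and contains a closed geodesic. By compactness, there is $r$ such that every thick point outside a compact subset of $\bar N_0$ is within distance $r$ of a closed geodesic of length at most $r$.
\end{proof}

We decrease $\ve$ so that closed geodesics of length at most $r$ lie in the interior of $N_0$.

Each cusp of $N$ is a limit of cusps, or of tubes whose cores have lengths tending to zero. Enumerate the cusps. Let $L_n$ consist of the cores corresponding to the first $j(n)$ of them, where $j(n)\to\infty$ so slowly that the total length of $L_n$ tends to zero. Let $X_n$ be $N_n\setminus L_n$ with the metric of (H5).

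We then have embeddings $\phi_n$ of larger and larger compact subsets of $N\cup\partial_\infty N$ into $X_n\cup\partial_\infty X_n$. They tend to isometries on compact subsets of $N$. We may assume that they take $\partial N_0$ into $\partial(X_n)_0$.

Apply Proposition \ref{links} to $L_n$, and let $S_n$ be the intersection of the levels with $E_0$. Suppose that a component of $S_n$ has an accidental parabolic. By (T1) there is an embedded annulus joining a non-peripheral curve of $S_n$ to $\partial_pE_0$, with interior disjoint from $S_n$. Enlarge the neighbourhood of $L_n\cup P$ along this annulus, thereby cutting $S_n$ along the curve.

After finitely many such steps we get an exterior $E\subset E_0$, which the levels meet in essential surfaces without accidental parabolics. By an isotopy we identify $E$ with $\overline{(X_n)}_0$. The slabs are carried along, and now extend into the cuspidal part. Let $\cf_n$ contain one of these surfaces from each parallelism class. We keep the other surfaces in thin neighbourhoods of their representatives.

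\begin{lemma}\label{regions}
After isotopies and passage to a subsequence, there is a locally finite family $\cf$ of disjoint compact incompressible surfaces in $N_0$ such that, on each compact set, $\phi_n^{-1}(\cf_n)=\cf$ for large $n$. Each \emph{region} into which $\cf$ cuts $\bar N_0$ has compact frontier.
\end{lemma}

\begin{proof}
A member of $\cf_n$ has bounded complexity and no accidental parabolics. A pleated representative therefore gives a representative of bounded area in $(X_n)_0$. Change the metrics near the cusp boundaries, in a uniform way, to product metrics. Cut off the flaring ends of $X_n$ farther and farther out, with product collars. Apply (T2), keeping the boundaries of the surfaces on the cusp boundary; this can be done by doubling along it.

By the monotonicity formula the least area surfaces have bounded electric diameter. So those which meet the image of a given compact set lie in the image of a larger one. There they form a smoothly precompact family, by the curvature estimate for stable minimal surfaces \cite{sch}. Their number is bounded, since two sufficiently close ones would be parallel. A diagonal argument and small isotopies give $\cf$.

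The members of $\cf$ are incompressible in $N$ because they are incompressible in every $X_n$. At most one of them lies in any product neighbourhood of an end, so $\cf$ is also locally finite in $\bar N_0$. A slab is adjacent to boundedly many of the surfaces, and hence so is a region.
\end{proof}

A compact connected set in a region, disjoint from $\cf$, is mapped by $\phi_n$ into a single slab for large $n$. Choose $D$ so that Lemma \ref{contact} holds for all non-elementary factors of slabs.

\subsection{The ends of a region}

\begin{prop}\label{tame}
A region $R$ has finitely many ends, and each is a degenerate end with a product neighbourhood.
\end{prop}

\begin{proof}
Let $\gamma$ be a closed geodesic of length at most $r$. Retract its electric $2D$-neighbourhood radially into $N_0$, and call a compact connected neighbourhood of the result the \emph{zone} of $\gamma$. By Lemma \ref{geod} there are zones arbitrarily far out in each end of $R$. We identify compact sets with their images under $\phi_n$.

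\smallskip
\noindent\emph{Claim. There is a constant $A$, and for each $q$ there is $m$, as follows. Given $m$ zones in $R$, far from each other and from $\cf$, and given $n$ large, there is a local homeomorphism $\pi\colon F\times[1,q]\to(X_n)_0$, where $F$ is a compact connected surface. It takes $\partial F\times[1,q]$ to the boundary. It maps $F\times\{1\},\dots,F\times\{q\}$ into distinct zones, each with area at most $A$.}
\smallskip

The $m$ geodesics give closed geodesics of $X_n$ lying in one slab. Cut the slab along discs missing them until $\partial_0$ is incompressible in their complement. Take a factor $W$ containing some of them. If it is elementary, it contains only one, which we erase. Otherwise apply Lemma \ref{contact}(2) in the cover $Y$ associated with $W$. We get a patch near one of the geodesics, and we erase that geodesic. Now cut along further discs if necessary, and repeat.

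Only boundedly many essential cuts are possible, so only boundedly many factors occur in this process. Thus a definite proportion of the geodesics are erased in one and the same $W$. Let $Z$ be the obstacle used for the last erasure in $W$. It is contained in the earlier obstacles in $W$, so all the patches found in $W$ are patches for $Z$. By Lemma \ref{patches}, if $m$ is large then $q$ of them are homotopic maps of one surface $F$.

Retract these patches radially into the preimage $Y_*\subset Y$ of $(X_n)_0$. They enter the cusps only to a bounded depth, so their areas stay bounded. Lift them to the cover of $Y_*\setminus Z$ associated with $\pi_1(F)$. A relative compact core of this cover is $F\times I$, so the lifts are homotopic to embeddings. By (T2) we can replace them by embeddings of bounded area lying over the same zones. These are disjoint, hence parallel by (T1). The product between the outermost two gives $\pi$, and proves the Claim.

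For integers $a<b$ let $d_{ab}(x)$ be the number of preimages of $x$ in $F\times[a,b]$. It is locally constant outside the zones containing $\pi(F\times\{a\})$ and $\pi(F\times\{b\})$. It vanishes outside a compact subset of the non-compact manifold $(X_n)_0$.

\smallskip
\emph{There are finitely many ends.} Otherwise take $q=4$. Choose a compact connected set $B\subset R$ containing the frontier of $R$, such that $R\setminus B$ has at least $m$ unbounded components. Put one zone far out in each of $m$ of them.

There is a proper ray in $(X_n)_0$ from $B$ which meets at most one zone. To find it, take any such ray, and replace its part before the last zone it meets by a path inside $B$ and the component containing that zone. Choose $a<b<c$ whose zones miss the ray. The zone of $b$ is joined to $B$, and so to infinity, avoiding the zones of $a$ and $c$. Hence $d_{ac}=0$ on it. But it contains $\pi(F\times\{b\})$, a contradiction.

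\smallskip
\emph{Each end $e$ is degenerate.} Suppose not. Since $e$ is isolated, we can choose successively zones $U_1,\dots,U_m$ and compact connected submanifolds $B_0,\dots,B_m$, all disjoint, as follows. Each $B_i$ contains the frontier of a one-ended neighbourhood $V_i$ of $e$ and lies in $V_i$. The $V_i$ decrease, and $U_i\subset V_{i-1}\setminus V_i$. Each $B_i$ contains a thick ball of a fixed radius. For $i\ge1$, the set $B_i$ contains a closed geodesic $\beta_i$ no power of which is homotopic in $N$ into $U_i$. The last requirement can be met by (H2) and Lemma \ref{geod}, because $e$ is not degenerate.

The set $V=\overline{V_0\setminus V_m}$ is compact, with frontier in $B_0\cup B_m$. The function $d_{1q}$ is constant on each of $B_0$ and $B_m$. It vanishes on at least one of them, since one of them is joined to infinity outside $V$. Its total variation is at most $2A$.

Join $B_0$ to $B_m$ by a shortest path in the thick part, and cover the path by a chain of embedded balls of fixed radius and bounded overlap. The Poincar\'e inequality in these balls bounds $|d_{1q}(B_0)-d_{1q}(B_m)|$ by a constant independent of $q$. So if $q$ is large, some $d_{a,a+1}$ vanishes on both $B_0$ and $B_m$. Then $\pi(F\times[a,a+1])\subset V$.

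This image joins two zones $U_i$ and $U_j$ with $i<j$, so it meets $B_i$. Thus $d_{a,a+1}>0$ on $B_i$, and a power of $\beta_i$ lifts to a loop in $F\times[a,a+1]$. That power is homotopic into $U_i$ inside $V$, and hence inside $N$. This contradicts the choice of $\beta_i$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{ss:A}
Take a compact connected subset of $\bar N_0$ which contains the conformal part and carries a non-elementary group. It meets finitely many regions. By Proposition \ref{tame} their union has finitely many ends $e$, all degenerate. Cut each of them off along a cross-section $F_e$, and let $K$ be the resulting truncation.

We take $F_e$ so far out that two conditions hold. First, it lifts to the interior of the convex core of the cover associated with the image of $\pi_1(F_e)$. Second, its electric $2D$-neighbourhood lies in a product region $\Pi_e$ of the end, extended into the adjacent cusps. Both conditions persist in $X_n$ for large $n$, with $D$ in place of $2D$. Fix such an $n$. We show that $\phi_n|K$ is admissible with $L=L_n$. Condition (ii) of Definition \ref{adm} holds by the construction of $\phi_n$.

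\smallskip
\emph{Condition (i).} The members of $\cf$ are horizontal. By Proposition \ref{links}(3) it suffices to make the $F_e$ lying in one slab horizontal for a filtration of that slab.

Let $Z$ be the union of the $F_e$ not yet treated. Pass to a level submanifold containing $Z$ whose $\partial_0$ is incompressible in the complement of $Z$. Let $W$ be a component meeting $Z$. By the first condition on the $F_e$, the set $Z\cap W$ is an obstacle in the cover associated with $W$. Lemma \ref{contact}(2) gives a patch $g|F$ with image in some $\Pi_e\setminus F_e$.

This set is homotopy equivalent to the double of $F_e$, and $g(\partial F)$ is homotopic into $\partial F_e$. Cut $F$ along the preimage of $\partial F_e$, after making that preimage essential. Some piece of negative Euler characteristic maps $\pi_1$-injectively to one side of $F_e$, boundary to boundary. It is therefore homotopic to a finite covering. If $F_e$ is closed, this applies to $F$ itself.

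It follows that this side of $F_e$ is incompressible in $W\setminus Z$, and that a finite cover of it is homotopic there into $\partial_0W$. By (T1) there is an embedded product $F_e\times I$, missing the rest of $Z$, which joins $F_e$ to an essential subsurface of $\partial_0W$. Push $\partial_0W$ across this product. We get a level which contains $F_e$ and encloses the rest of $Z$. Repeating the process proves (i).

\smallskip
\emph{Condition (iii).} Let $O$ be a component of the closure of $E\setminus K$. By (T1) it suffices to consider embedded spheres, annuli and tori. The manifold $E$ is pared, and $\pi_1(K)$ has non-abelian image in $\pi_1(E)$. So a ball, solid torus or region of parallelism in $E$ whose frontier lies in $O$ cannot contain $K$, and lies in $O$. This disposes of spheres and annuli. It also disposes of all incompressible tori $T\subset O$, except possibly those which lie in a ball of $E$.

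Such a $T$ has trivial image in $\pi_1(X_n)$. It is incompressible in the complement of $\bigcup F_e$, because the other surfaces bounding $O$ are incompressible in $X_n$. Its curves of intersection with any surface incompressible in $X_n$ are trivial. So we can isotope $T$, in the complement of $\bigcup F_e$, into a slab. We can then isotope it successively off the discs and the products $F_e\times I$ used in the proof of (i). Finally $T$ lies in a factor of the slab which misses every $F_e$. This factor is $\pi_1$-injective in $X_n$, so $T$ compresses in it. This contradiction proves (iii), and Theorem \ref{A}. \qed

\subsection{Proof of Theorem \ref{B}}
Let $N=\hh^3/G$ be layered over $(M,P)$. If $(M',P')$ is a factor, then $\cg(M',P')\subset\cg(M,P)$. Indeed, $M$ is obtained from $M'$ and other factors by attaching 1-handles. We can attach these to geometrically finite structures by Klein combination along smaller and smaller round discs. By (T3) we may therefore assume that $\bar N_0$ is exhausted by truncations $K_1\subset K_2\subset\cdots$ which embed admissibly in $M$ itself.

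Let $F_i$ be the frontier of $K_i$. Its components are horizontal, so they have bounded complexity. The group $G_i=\pi_1(K_i)$ injects into $G$. By tameness, $\hh^3/G_i$ is a minimally parabolic structure on $(K_i,P_i)$, where $P_i$ is the union of $\partial_pK_i$ and some annuli in $F_i$. Call the components of $F_i\setminus P_i$ \emph{inner}. A compressible component of $F_i$ cuts off a degenerate end. Hence the geometrically finite inner components are incompressible, and Lemma \ref{rigid} applies to $G$.

We shall twice use the following remark. Suppose that a connected graph in a 3-manifold misses a map properly homotopic to a system of essential discs or annuli. Then each lift of a loop of the graph has zero intersection number with each lift of the system. So the group of the graph has no hyperbolic element on the dual tree, and it fixes a vertex.

\smallskip
\emph{Step 1: shortening curves on the geometrically finite inner components.}
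These components have pants decompositions of uniformly bounded length, by Bers's theorem. Given $\delta>0$, we can make all the curves shorter than $\delta$ by a quasiconformal deformation of $G_i$ supported on these components, with dilatation depending only on $\delta$.

A limit of these deformations as $i\to\infty$ is a deformation of $G$. It is conformal on $\Omega_G$, since each component of $\Omega_G$ is a non-inner component of $\Omega_{G_i}$ for large $i$. By Lemma \ref{rigid} it is trivial. Letting $\delta=\delta_i$ tend to zero slowly, we obtain a strong approximation of $G$.

\smallskip
\emph{Step 2: the degenerate inner components.}
Fix $i$, and suppose that the manifold $Y$ obtained in Step 1 has degenerate ends. Approximate it by geometrically finite manifolds using (H4). Shorten pants decompositions of the new components of the conformal boundary as in Step 1. By (H7) the deformed manifolds still converge strongly to $Y$, and we can let the lengths tend to zero.

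Eventually none of these curves is null-homotopic. To see this, choose a graph carrying $\pi_1(Y)$ in the interior of $C(Y)$. Its images lie at a definite depth in the convex cores of the approximating manifolds. By (H8), a short null-homotopic curve bounds a singular disc missing this graph. This contradicts the remark above.

We now have a strong approximation $(G_i,\rho_i)$ by geometrically finite structures on $(K_i,P_i)$. The inner components have a pants decomposition $\cp_i$, whose curves are non-trivial in $K_i$ and have conformal lengths tending uniformly to zero.

\smallskip
\emph{Step 3: pinching.}
The multicurve $\cp_i$ need not be pinchable. Let $T_i$ be the union of $P_i$ and a neighbourhood of $\cp_i$ in $\partial K_i$. By (T1) there is a disjoint union $\cv_i$ of solid tori and thickened tori, meeting $\partial K_i$ in $T_i$, which encloses all essential annuli of $(K_i,T_i)$. The components of $\overline{K_i\setminus\cv_i}$ are pared by the frontier of $\cv_i$. As $(K_i,P_i)$ is pared, each component of $\cv_i$ contains at most one component of $P_i$, and is then a collar of it.

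Each frontier annulus of $\cv_i$ joins two curves which are short or peripheral in the conformal boundary. By (H8) and a straight homotopy, it is properly homotopic to an annulus which meets the convex core only where the injectivity radius tends to zero. A given finitely generated non-elementary subgroup of $G$ is carried, for large $i$, by a graph in the convex core along which the injectivity radius is bounded below. By the remark, the subgroup lies in the group of one component.

So there are components $K_i'$ of $\overline{K_i\setminus\cv_i}$ whose groups $G_i'$, with the restrictions of $\rho_i$, form a strong approximation of $G$. The collars of $\cp_i$ adjacent to $K_i'$ lift to the conformal boundary of $\rho_i(G_i')$. Thus the cores of the non-parabolic frontier annuli of $K_i'$ are short there. They form a pinchable pants decomposition of the components which they meet. Proposition \ref{pinch} gives a strong approximation $(G_i',\rho_i')$ in which the whole frontier of $K_i'$ is parabolic.

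Let $Y_i=\hh^3/\rho'_i(G_i')$. Each pair of pants of $F_i\setminus T_i$ belonging to $K_i'$ is represented by a totally geodesic thrice-punctured sphere, which cuts off a funnel of $Y_i$.

These funnels go to infinity. Otherwise a subsequence of their groups converges to a Fuchsian group $\Phi<G$ of the first kind, one of whose discs is a component of $\Omega_G$. For large $i$ the Fuchsian group $\rho_i'(\Phi)$ then preserves two components of the domain of discontinuity, one lying over $F_i$ and one over $\partial_\infty K_i$. These must be its two discs, so $\rho_i'(G_i')$ and $G$ have round circles as limit sets. But then both discs lie over $\partial_\infty K_i$ for large $i$, a contradiction.

\smallskip
\emph{Step 4: gluing.}
Embed $K_i$ admissibly in $M$, with level link $L$. Let $\cp$ be the pants decomposition of $F_i$ given by $T_i$. By condition (iii) and (H3), $F_i$ has a pants decomposition $\cp''$ which is pinchable in the complementary pieces $O$. Choose a third pants decomposition $\cp'$ having no curve in common with $\cp$ or $\cp''$. Place $\cp'$ and then $\cp''$ on parallel copies of $F_i$ outside $K_i$. They are horizontal for a refinement of the filtration.

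We use the following pieces: the components of $\overline{K_i\setminus\cv_i}$; the two layers of products between the copies of $F_i$, pared by their vertical boundaries and by $\cp,\cp'$ or $\cp',\cp''$; and the pieces $O$, with $\cp''$ added to their parabolic loci. Give $K_i'$ the structure $Y_i$. Give the other pieces any geometrically finite, minimally parabolic structures.

Cut off the funnels beyond the thrice-punctured spheres which come from the copies of $F_i$. Glue the pieces along these totally geodesic surfaces by isometries. Each annulus in condition (ii) matches a puncture of the conformal boundary of one piece with a puncture of another. Cut off a small half-space modulo the parabolic element at each of them, far from the base point of $Y_i$, and glue along the resulting totally geodesic annuli.

Horocycles of equal length match under all these gluings. The result $Z_i$ is therefore complete and geometrically finite. It contains an isometric copy of a ball about the base point of $Y_i$, whose radius tends to infinity. Hence $Z_i\to N$ geometrically.

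\smallskip
\emph{Step 5: filling.}
The components of $\cv_i$ which meet $\partial_pK_i$ are collars, and are absorbed in the cusps. So $Z_i$ is a hyperbolic structure on $(M,P)$ with $L$, $\cp'$, $\cp''$ and the remaining solid tori of $\cv_i$ removed.

Each remaining solid torus meets a level in an annulus around a curve $c$ of $\cp$. Twist its meridian $k$ times along $c$. These slopes are distinct, since $c$ is not a meridian. Filling along such a slope amounts to restoring the solid torus and regluing the level by a power of the Dehn twist about $c$. Likewise, twisting gives infinitely many slopes at each horizontal curve and at each root.

By Lemma \ref{twist}, every simultaneous filling along these slopes is homeomorphic to $(M,P)$. By (H5), long fillings of this kind converge geometrically to $Z_i$. So the group of $Z_i$ lies in $\cg(M,P)$. Since $\cg(M,P)$ is closed, it contains $G$. \qed

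\subsection{Proofs of Corollaries \ref{C} and \ref{D}}

\begin{proof}[Proof of Corollary \ref{C}]
Being layered is a topological condition on $\bar N_0$ and its conformal part. Suppose that $G$ is finitely generated. The frontier of a large truncation lies in product neighbourhoods of the degenerate ends, and so consists of cross-sections. Thus all large truncations are isotopic to the one in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Let $G_n\to G$, and take a finite subset of $G$ generating a non-elementary group. Approximations of its elements generate subgroups of $G_n$ of bounded rank. These are free, or in the quasi-Fuchsian case possibly closed surface groups. A subsequence has a fixed topological type, and converges to a subgroup of $G$ containing the given subset. Now apply Theorem \ref{A}.

Conversely, subgroups containing larger and larger finite subsets converge geometrically to $G$. By Theorem \ref{B} and (H4), each of them is a limit of Schottky groups or of quasi-Fuchsian groups, as the case may be.

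It remains to see that a Schottky group is a limit of quasi-Fuchsian groups. It is the deformation of a Fuchsian Schottky group $\Phi$ by a Beltrami differential $\mu$. By \cite{sc}, $\Phi$ is the intersection of a decreasing sequence of cocompact Fuchsian groups $\Phi_j$. Restrict $\mu$ to Dirichlet domains of $\Phi_j$ with fixed centres in the two discs, and extend it $\Phi_j$-invariantly. These differentials converge to $\mu$ almost everywhere. So the corresponding quasi-Fuchsian groups converge geometrically to the given group.
\end{proof}

\end{document}
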